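\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\Sch}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\Hh}{\widehat H}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\title[Torelli Theorem for a Quadric and a Cubic]{Global Torelli Theorem for the Intersection of a Quadric and a Cubic in $\BP^5$}
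\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C34, 14J45, 14K30 primary}
\keywords{Torelli theorem, Fano threefold, intermediate Jacobian, cubic fivefold, theta divisor}

\begin{document}
\begin{abstract}
The intermediate Jacobian of a smooth intersection of a quadric and a cubic in $\BP^5$ is a principally polarized abelian variety of dimension $20$. We prove that it determines the threefold, with no generality assumption. The proof passes through cubic fivefolds, whose theta divisors we parameterize by cubic sixfolds with a Hodge class of square $-14$.
\end{abstract}
\maketitle

\section{Introduction}
Let $Z=\{Q=C=0\}\subseteq\BP^5$ be a smooth complex complete intersection of a quadric and a cubic. These are the prime Fano threefolds of genus four, and they depend on $34$ moduli. The intermediate Jacobian defines the period map
\begin{equation}\label{period}
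Z\mapsto (JZ,\Theta)\in\mathsf A_{20}.
\end{equation}

For cubic threefolds, Clemens and Griffiths \cite{CG} proved that the period map is injective, and the cubic is in fact the tangent cone at the only singular point of $\Theta$ \cite{B82}. The Torelli theorems for intersections of three quadrics \cite{D89} and for quartic double solids \cite{V88,D90} also rest on the geometry of $\Theta$.

Much less is known for $Z$. By Flenner \cite{Fl}, the differential of \eqref{period} is injective. Donagi's variational method \cite{Do} was extended to certain complete intersections by Konno \cite{Ko}, and Voisin \cite{V26} recently applied it to other Fano threefolds, but it only concerns general members of a family. To our knowledge the following has remained open.

\begin{question}\label{Q}
Is the period map \eqref{period} injective?
\end{question}

\subsection{Fano Threefolds of Genus Four}
Our main result answers Question \ref{Q}.

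\begin{theorem}(cf.\ Theorem \ref{main})\label{intromain}
Two smooth intersections of a quadric and a cubic in $\BP^5$ are isomorphic if their principally polarized intermediate Jacobians are isomorphic.
\end{theorem}

The quadrics are allowed to be singular. The invariant we use is the space $\cG(JZ)$ of quartic terms of those sections of $\mathcal O(2\Theta)$ that vanish to order four at the origin. For Jacobians of curves this space was studied by van Geemen and van der Geer \cite{GG}. There it is constrained by the KP equation, which gave Dubrovin \cite{Du} a proof of the Torelli theorem. We bound $\cG(JZ)$ from below and from above, and show that the lower bound for one threefold is compatible with the upper bound for another only if the two are isomorphic.

\subsection{Theta Divisors of Cubic Fivefolds}
Both bounds come from smoothing the cubic fivefold $x_0Q+C=0$. This degeneration was studied by Iliev and Manivel \cite{IM}, and is parallel to the one relating cubic threefolds to curves of genus four \cite{CM}. For a smooth cubic fivefold $X$, the tangent space of $JX$ is a space of symmetric $7\times7$ matrices.

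\begin{theorem}(cf.\ Theorems \ref{seven} and \ref{param})\label{introfive}
Let $X$ be a general cubic fivefold, and let $\Theta\subseteq JX$ be the monodromy invariant symmetric theta divisor.

(1) $\Theta$ has multiplicity seven at the origin, and its tangent cone is given by the determinant.

(2) For $X$ in a nonempty analytic open set, an open subset of $\Theta$ consists of Abel--Jacobi invariants of primitive Hodge classes of square $-14$ on cubic sixfolds containing $X$.
\end{theorem}

Part (1) yields the lower bound. Part (2) plays the role that differences of skew lines play in \cite{CG}. With the heat equation it yields differential equations for the theta function (Theorem \ref{eqX}), and these give the upper bound.

\subsection*{Outline}
Section \ref{s2} collects facts on theta functions, Jacobian rings and periods. Sections \ref{s3} and \ref{s4} prove the two parts of Theorem \ref{introfive} and draw their consequences for $\cG$. Section \ref{s5} proves Theorem \ref{intromain}. Section \ref{s6} contains a birational application and a question.

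\section{Preliminaries}\label{s2}

\subsection{Theta Functions of Second Order}
Let $(A,\Theta)$ be a principally polarized abelian variety, with $\Theta=\{\theta=0\}$ symmetric and with cotangent space $H$. All sections of $\mathcal O(2\Theta)$ are even. Let $\Gamma_0\supseteq\Gamma_{00}$ be the spaces of sections vanishing at the origin to order at least two and four. The quartic terms of the elements of $\Gamma_{00}$ form a subspace
$$\cG(A)\subseteq\Sym^4H,$$
which depends only on the polarized variety. We use the following standard facts \cite{BL,GG,EL}.
\begin{itemize}
\item[(T1)] For each $x$, the function $K_x(u)=\theta(x+u)\theta(x-u)$ is a section of $\mathcal O(2\Theta)$. The $K_x$ with $x\in\Theta$ span $\Gamma_0$. This follows from the addition formula, since a section vanishing on $\Theta$ is a multiple of $\theta^2$.
\item[(T2)] Suppose $A$ is indecomposable. Then $\Theta$ is irreducible and normal, and $H^0(\mathcal O_\Theta(\Theta))$ is spanned by the first derivatives of $\theta$. The $2$-jet map $H^0(\mathcal O(2\Theta))\to\C\oplus\Sym^2H$ is onto, and $|2\Theta|$ is an immersion away from the points of order at most two.
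\end{itemize}
In particular, $\Gamma_{00}$ forms a vector bundle in any family of indecomposable varieties.

\subsection{Cubic Fivefolds}
Let $S=\C[x_0,\dots,x_6]$. For $F\in S_3$, let $I=I(F)$ be the Jacobian ideal and $R=S/I$. If $F$ is not a cone, then $H_F=R_2$ has dimension $21$. We regard a linear form on $S_2$ as a symmetric $7\times 7$ matrix $N$, so $T_F=H_F^*$ is the space of matrices annihilating $I_2$. The discriminant $\Delta(F)$ has degree $448$.

Suppose $X=\{F=0\}$ is smooth. Then $A\mapsto\Res A\Omega/F^3$ identifies $H_F$ with $H^{3,2}(X)$, and $JX=T_F/H_5(X,\Z)$. A symplectic basis $a_i,b_i$ of $H_5(X,\Z)$ gives a period matrix $\tau$ and a basis $z_1,\dots,z_{21}$ of $H_F$ dual to the $a_i$. We use the $z_i$ as coordinates on $T_F$.

For $B\in S_3$, consider the bilinear form $\kappa_F(B)=\frac1{4\pi i}\partial_B\tau$ on $H_F$. By Carlson and Griffiths \cite{CaG}, $\kappa_F(B)(A,A')$ is a linear function of the class of $BAA'$ in $R_7$. So for $\ell\in S_1$ the form
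\begin{equation}\label{P}
P_\ell(A,A',A'')=\kappa_F(\ell A)(A',A'')
\end{equation}
is symmetric on $H_F$. It is the Donagi--Markman cubic \cite{DM} of the integrable system in \cite{IM}. We view it both as a linear form on $\Sym^3H_F$ and as a differential operator $P_\ell(\partial):\Sym^4H_F\to H_F$.

The monodromy group of smooth cubic fivefolds is Zariski dense in the symplectic group and fixes a theta characteristic \cite{B86}. We write $\theta$ for the theta series with this characteristic, and $\Theta$ for its divisor. Vanishing cycles are primitive vectors. If a vanishing cycle $\delta$ lies in the span of the $a_i$, invariance under its Picard--Lefschetz transformation means that
\begin{equation}\label{half}
n(\delta)\in\tfrac12+\Z\quad\text{for every summation index $n$ of $\theta$.}
\end{equation}

\subsection{The Singular Cubic Attached to $Z$}
Let $W=\langle x_1,\dots,x_6\rangle$, let $Z=\{Q=C=0\}\subseteq \BP^5$ be smooth, and put $F=x_0Q+C$. The only singular point of $X=\{F=0\}$ is $p=[1:0:\dots:0]$. It is of type $A_e$, where $e=1$ if $Q$ has rank $6$ and $e=2$ if $Q$ has rank $5$. No smaller rank occurs. Put
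$$\Hh=W\cdot S_1=\Sym^2W\oplus x_0W,\qquad H_Z=\Hh/I_2\subseteq H_F,\qquad T_Z=H_Z^*.$$
We write $\Hh^k$ for the image of $\Sym^k\Hh$ in $S_{2k}$. A linear form on $\Hh$ is a pair $(M,w)$, with $M$ a symmetric form on $W$ and $w\in W^*$. It is a matrix $N$ with the entry $N_{00}$ omitted, and
\begin{equation}\label{dphi}
\det N=N_{00}\,d+\varphi,\qquad d=\det M,\quad \varphi=-w^t\adj(M)\,w.
\end{equation}

Part (2) of the next lemma is a version of Donagi's symmetrizer lemma \cite{Do}.

\begin{lemma}\label{koszul}
(1) The Koszul complex of the partial derivatives of $F$ resolves $R$ in degrees $\le6$. In particular, $\dim R_6=7$.

(2) Let $U\subseteq S_1$ have dimension four. For $j\le3$, no nonzero element of $R_j$ is killed by $U$. For $j=0,1$, every linear map $\psi:U\to R_{j+1}$ with $\ell\psi(\ell')=\ell'\psi(\ell)$ is multiplication by an element of $R_j$.
\end{lemma}
\begin{proof}
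Call the complex $\mathbf K$. The seven partials define a scheme $\Sigma$ of length $e\le2$. Hence $H_i(\mathbf K)=0$ for $i\ge2$. By local duality $H_1(\mathbf K)_j$ is dual to $H^1(\mathcal I_\Sigma(7-j))$, which is zero for $j\le6$. This proves (1).

Part (2) says that $\Ext^i_S(S/(U),R)_j=0$ for $i=0$, $j\le3$ and for $i=1$, $j\le1$. In these ranges $H_1(\mathbf K)_{j+i+2}=0$, so this group is a quotient of
$$\Ext^i_S(S/(U),\mathbf K)_j=H_{4-i}(\mathbf K\otimes S/(U))_{j+4}.$$
The latter vanishes because $\mathbf K_{4-i}$ is generated in degree $8-2i>j+4$.
\end{proof}

\begin{lemma}\label{polar}
(1) For $0\neq g\in S_1$, multiplication $g:S_1\to H_F$ has kernel of dimension at most two. This also holds for smooth $F$.

(2) Let $K\subseteq W$ be general of dimension at most three. Then $K\cdot S_1\to H_Z$ is injective. A general $(M,w)\in T_Z$ with $K\subseteq\ker M$ has $\ker M=K$, and $w|_K$ is general in $K^*$.
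\end{lemma}
\begin{proof}
If the kernel in (1) has dimension $k$, then $7-k$ quadrics cut out the finite set $\operatorname{Sing}X\cap\{g=0\}$ in $\BP^5$. So $k\le2$.

The set $\{(v,v'):\partial_v\partial_{v'}F=0\}\subseteq\BP^6\times\BP^6$ meets the diagonal in a finite set, so it has dimension at most $6$. Hence the polars $\partial_vF$ of rank at most $r$ form a family of dimension at most $r$. A quadric of rank $7$ contains no $3$-plane. On a quadric of rank $r=6,5,4,3,2,1$, the $3$-planes through $p$ form a family of dimension at most $1,3,4,4,6,6$ respectively. The one exception is rank $6$ with vertex $p$, where the dimension is $3$, and such polars move in dimension $e-1\le1$. In total, the $3$-planes through $p$ lying on some polar depend on at most $8$ parameters. Since $\dim Gr(3,W)=9$, the injectivity follows.

By injectivity, $w|_K$ can be prescribed freely. Since $\dim(I_2\cap\Sym^2W)=e$, the matrices $M$ which occur form a subspace of codimension at most two in the symmetric forms on $W/K$. A space of singular symmetric $n\times n$ matrices has codimension at least $n$ \cite{Me}, so the general $M$ has kernel exactly $K$.
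\end{proof}

\subsection{Periods near the Singular Cubic}\label{nodal}
The blow-up $\widetilde X$ of $X$ at $p$ is the blow-up of $\BP^5$ along $Z$, so $J\widetilde X=JZ$. By the Cayley trick \cite{Ko,Di}, the residues of $A\Omega/F^3$ with $A\in\Hh$ identify $H_Z$ with $H^{3,2}(\widetilde X)$, holomorphically in $(Q,C)$. Thus $H_Z$ is the cotangent space of $JZ$.

Suppose $e=1$; every cubic with a single node is of this form. On nearby cubics take $a_1$ to be the vanishing cycle. Then $a_1^\perp/a_1=H_5(\widetilde X,\Z)$. The $a$-periods of $A\Omega/F^3$ are holomorphic near $F$, and at $F$ the $a_1$-period is a nonzero constant times $A(p)/\sqrt{\det Q}$. So the $a$-period matrix remains invertible at $F$, and $z'=(z_2,\dots,z_{21})$ becomes the normalized basis of $H_Z$. By \cite{Sc}, $q=e^{2\pi i\tau_{11}}$ is $\Delta$ times a unit, and the other $\tau_{ij}$ are holomorphic. By \eqref{half}, $q^{-1/8}\theta$ is holomorphic, and at $F$ it equals
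\begin{equation}\label{limit}
e^{\pi iz_1}\theta_+(z')+e^{-\pi iz_1}\theta_-(z').
\end{equation}
Here $\theta_\pm$ is a nonzero multiple of $\theta_Z(z'\pm b)$, where $\theta_Z$ is a theta function of $JZ$ with half-integral characteristic and $b=\frac12(\tau_{1j})_{j\ge2}$.

Now let $e$ be arbitrary. A cubic $B\in W\cdot\Hh$ is a first order deformation of $(Q,C)$. Let $\kappa_Z(B)$ be $\frac1{4\pi i}$ times the corresponding derivative of the period matrix of $Z$.

\begin{lemma}\label{ivhs}
(1) If $\kappa_Z(B)=0$, then $B\in I_3$.

(2) For $\ell\in W$, the form $P_\ell(A,A',A'')=\kappa_Z(\ell A)(A',A'')$ is symmetric on $H_Z$. If $e=1$, the forms \eqref{P} for $F_s=F+sx_0^3$ converge as $s\to0$, and their limit restricts to $P_\ell$.

(3) If $r\in\Sym^2H_Z$ and $P_\ell(r\cdot H_Z)=0$ for all $\ell\in W$, then $r$ maps to zero in $R_4$.
\end{lemma}
\begin{proof}
By the infinitesimal Torelli theorem \cite{Fl}, $\kappa_Z$ is injective on the $34$-dimensional space of first order deformations of $Z$. Trivial deformations lie in $I_3$, which gives (1).

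Let $e=1$. The local equation of $F_s$ has its critical point at $p$, where $\ell$ vanishes. So $\partial_{\ell A}\log\Delta$ is bounded along $F_s$, and $\kappa_{F_s}(\ell A)$ converges for all $A\in S_2$. For $A\in\Hh$ the limit restricts to $\kappa_Z(\ell A)$. This proves (2), and shows that every $\kappa_Z(B)$ factors through
$$E=\Hh^2/(I_2\Hh+\C x_0^2Q).$$
Symmetry and this factorization persist for $e=2$ by continuity. By Lemma \ref{koszul}(1), $\dim E=203-(7\cdot27-21)-1=34$. So the image of $\kappa_Z$ is $E^*$. In (3), $r$ is therefore zero in $E$, and $E$ maps to $R_4$.
\end{proof}

\section{The Point of Multiplicity Seven}\label{s3}
In this section we compute the leading term of $\theta$ and deduce a lower bound for $\cG(JZ)$.

Volume forms on $S_2$ and $S_1^*$ induce one on $H_F$ through the sequence $0\to S_1^*\to S_2\to H_F\to0$. Let $\rho$ be the determinant of the $a$-periods with respect to it. As with Klein's sigma functions of curves (see \cite{BEL}), we normalize by the discriminant:
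$$\sigma_F=\rho^{-1/2}\Delta^{-1/8}\,\theta.$$
By the transformation law of $\theta$, this function on $T_F$ is well defined up to an eighth root of unity and the exponential of a quadratic form.

\begin{theorem}\label{seven}
There is a constant $c\ne0$ such that, up to a root of unity, $\sigma_F(N)=c\det N+O(N^9)$ for all smooth $F$.
\end{theorem}

\subsection{The Segre Cubic Fivefold}
\begin{lemma}\label{segre}
For general $F$, the order of $\theta$ at the origin is at most seven.
\end{lemma}
\begin{proof}
For $r\in\C^8$ with $\operatorname{Re}r_i>0$, consider
$$X_r=\Big\{\sum y_i^3=\sum r_i^{2/3}y_i=0\Big\}\subseteq\BP^7.$$
Its singular points are the nodes $(\pm r_i^{1/3})$, for the choices of signs with $\sum\pm r_i=0$. At $r=\mathbf 1=(1,\dots,1)$ there are $35$ nodes $p_\alpha$, one for each splitting of $\{1,\dots,8\}$ into two halves. We index a splitting by the triple $\alpha\subseteq\{1,\dots,7\}$ in the same half as $8$. Let $\xi_i(\alpha)$ be $1$ if $i\in\alpha$, and $0$ otherwise. Over any field, the functions $1,\xi_i,\xi_i\xi_j$ span a space of dimension $21$ \cite{Fr,Wi}.

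The vanishing cycles $\delta_\alpha$ span an isotropic lattice $\Lambda$, of rank at most $21$. By symmetry we can orient them so that the limit of the $\delta_\alpha$-period of $A$ is $A(p_\alpha)$ times a common constant. Hence $\Lambda$ has rank $21$, and the linear relations among the $\delta_\alpha$ are those satisfied by the functions $1,\xi_i,\xi_i\xi_j$. In particular, if $\mathcal P$ is the set of lines of a Fano plane on $\{1,\dots,7\}$, then
\begin{equation}\label{design}
\sum_{\alpha}\delta_\alpha=5\sum_{\alpha\in\mathcal P}\delta_\alpha.
\end{equation}

We claim that $\Lambda$ is primitive. Let $\mathcal C\subseteq\mathbb R_{>0}^8$ be the convex cone on which any three coordinates add up to less than half of the total. In the tube $\operatorname{Re}r\in\mathcal C$, the singular fibers lie over $35$ hyperplanes through $\mathbf 1$. Contracting radially to $\mathbf 1$, we see that the $\delta_\alpha$ are the vanishing cycles throughout the tube, and that the monodromy there is trivial on $H_5/\Lambda$. Along the facet $r_1+r_2+r_3=r_4+\dots+r_8$ one more node appears. Its vanishing cycle $\beta$ is well defined up to sign and modulo $\Lambda$. We compute $\langle\beta,\delta_\alpha\rangle$ at two points.
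\begin{itemize}
\item At $r=(\frac32,\frac32,2,1,1,1,1,1)$, an interior point of the facet, this node and the node $1245|3678$ are distinct. So their vanishing cycles are disjoint.
\item At $r=(\frac43,\frac43,\frac43,0,1,1,1,1)$, this node and the node $1234|5678$ merge to an $A_2$ point. Fixing a small $r_4>0$ and varying $r_1$ gives a morsification, and the open segment between its two critical values lies in $\mathcal C$. So the intersection number is $\pm1$.
\end{itemize}
By symmetry, $\langle\beta,\delta_\alpha\rangle=\pm1$ for the five splittings that keep $1,2,3$ together, and it is $0$ for the others. The five signs agree, since their sum is divisible by $5$ by \eqref{design}. The same holds for any triple in $\{1,\dots,8\}$. So the image of $H_5(X_r,\Z)\to\Z^{35}$ contains the functions
$$\xi_i\xi_j,\qquad \xi_i\xi_j\xi_k+(1-\xi_i)(1-\xi_j)(1-\xi_k)\qquad (i,j,k\text{ distinct}).$$
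It then contains $1-\xi_i-\xi_j-\xi_k$, hence $\xi_i-\xi_j$ and $1-3\xi_i$. It also contains $2\xi_i=\sum_{j\ne i}\xi_i\xi_j$ and $3=\sum_{i<j}\xi_i\xi_j$, hence $1$ and $\xi_i$. The map thus has rank $21$ modulo every prime, which proves the claim.

Take the $a_i$ to be a basis of $\Lambda$. By \eqref{half} and the claim, $\theta$ is summed over \emph{all} $n\in\Hom(\Lambda,\mathbb Q)$ with every $n(\delta_\alpha)\in\frac12+\Z$. One of these, $n_0$, has $n_0(\delta_\alpha)=\frac12$ for all $\alpha$. On a general disc through $\mathbf 1$ with parameter $s$, the matrix $\tau-\frac{\log s}{2\pi i}\sum\delta_\alpha\otimes\delta_\alpha$ is holomorphic \cite{Sc}. Therefore
$$\lim_{s\to0}s^{-35/8}\theta=\sum_{n:\ \text{all }n(\delta_\alpha)=\pm1/2}c_ne^{2\pi i\,n(z)},\qquad c_n\ne0.$$
Apply the operator $\prod_{\alpha\in\mathcal P}(\frac12+\frac1{2\pi i}\partial_{\delta_\alpha})$ of order seven. It kills each term unless $n(\delta_\alpha)=\frac12$ on $\mathcal P$, and then $n=n_0$ by \eqref{design}. So the limit has a nonzero $7$-jet at the origin.
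\end{proof}

\subsection{The Tangent Cone}
\begin{proof}[Proof of Theorem \ref{seven}]
Let $m\le7$ be the order of $\theta$ for general $F$, and let $\sigma_m(F,N)$ be the term of degree $m$ of $\sigma_F$. It is well defined up to an eighth root of unity. By Section \ref{nodal}, each branch extends holomorphically across the cubics with one node. The set of cubics with at most one node has complement of codimension two in $S_3$, so it is simply connected. Hence $\sigma_m$ is single valued on it.

The pairs $(F,N)$ with $N\ne0$ and $N(I_2)=0$ form a vector bundle of rank $77$ over the nonzero matrices. In it, the cubics with worse singularities have codimension at least two. Indeed, the fibers over $S_3$ have constant dimension away from the cones, and the cones contribute dimension at most $62+28=90$ out of $105$. So $\sigma_m$ extends to the whole bundle.

Replacing $F$ by $sF$ multiplies $z(N)$ by $s^3$, $\rho$ by $s^{-63-7}$ and $\Delta$ by $s^{448}$. So $\sigma_m$ is homogeneous in $F$ of degree
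$$3m+35-56=3(m-7)\le 0.$$
Thus $m=7$ and $\sigma_7$ does not depend on $F$. It is a nonzero $SL_7$-invariant of degree seven of $N$, so it is a multiple of $\det N$. In particular $\theta$ is odd.
\end{proof}

\subsection{Quartics on $JZ$}
Let $\D=\C[\eta]/(\eta^2)$, and put $D(M,w)=\det(M-\eta\,ww^t)=d+\eta\varphi$.

\begin{definition}\normalfont
For $v\in T_Z$, let $f_v$ be the part of $D(v+y)D(v-y)$ of degree four in $y\in\Hh^*$. Let $\cA\subseteq\Sym^4\Hh$ be the span of the coefficients of $1$ and $\eta$ in all $f_v$.
\end{definition}

\begin{proposition}\label{lower}
For every smooth $Z$, the image of $\cA$ in $\Sym^4H_Z$ lies in $\cG(JZ)$. If $e=1$, then $2b\ne0$ in $JZ$.
\end{proposition}
\begin{proof}
Let $e=1$. By Theorem \ref{seven}, the function \eqref{limit} is odd and begins with a nonzero multiple of $\det N$. So $\theta_-(z')=-\theta_+(-z')$. Modulo $H_Z$, the form $z_1$ is a nonzero multiple of $N_{00}$. Comparing with \eqref{dphi} gives
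$$\theta_+=c_1d+(c_2\varphi+ld)+O(z'^8),\qquad c_1c_2\neq0,\quad l\in H_Z.$$
Expand $\theta_+(v+y)\theta_+(v-y)$ in $v$. Its parts of degree $8$ and $9$ are sections of $\mathcal O(2\Theta)$ in $y$. Being even, both lie in $\Gamma_{00}$. Their quartic terms span the image of $\cA$, since $ld$ only contributes $l(v)$ times a multiple of the first one. If $2b=0$, then $\theta_+$ would be even up to the exponential of a linear form, and $d$ would divide $\varphi$ on $T_Z$. This contradicts Lemma \ref{polar}(2) with $\dim K=1$.

Let $e=2$, and consider $F_s=F+sx_0^3$ with $s=\epsilon^6$. The Milnor lattice of $A_2$ is unimodular, and its orthogonal complement is $H_5(\widetilde X,\Z)$. Take $a_1,b_1$ in the Milnor lattice. Periods over the complement are holomorphic in $s$. The spectral numbers of $A_2$ in six variables are $3\pm\frac16$, so the $a_1$-period of $A\Omega/F_s^3$ is $c'A(p)\epsilon^{-1}+O(\epsilon)$ with $c'\ne0$. It follows that $\rho$ has order $-1$ in $\epsilon$, that $z'$ tends to the normalized basis of $H_Z$, and that $z_1/\epsilon$ tends to some $z_0\in H_F\setminus H_Z$. As $\Delta$ has order $12$, the function $\sigma_{F_s}$ is $\epsilon^{-1}\theta$ times a unit.

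The monodromy has order six, so $\tau$ is holomorphic in $\epsilon$ and block diagonal at $\epsilon=0$. The characteristic is odd on the Milnor lattice by \eqref{half}. Expanding $\theta$ to first order in $\epsilon$, we find that $\sigma_{F_s}$ tends to a nonzero multiple of
$$z_0\,\theta_Z(z')+\partial_u\theta_Z(z'),\qquad u=\lim\,(\tau_{1j})_{j\ge2}/2\pi i\epsilon.$$
Theorem \ref{seven} now shows that $\theta_Z$ begins with $c_1d$ and $\partial_u\theta_Z$ begins with $c_2\varphi+ld$, where $c_1c_2\ne0$. We conclude as before, using $\theta_Z(v+y)\theta_Z(v-y)$ and its derivative with respect to $v$ in the direction $u$.
\end{proof}

\section{Hodge Classes on Cubic Sixfolds}\label{s4}
In this section we parameterize an open subset of $\Theta\subseteq JX$ and derive differential equations for $\cG(JX)$.

\subsection{A Class on the Fermat Sixfold}
\begin{proposition}\label{fermat}
The Fermat cubic $Y=\{\Phi=\sum y_i^3=0\}\subseteq\BP^7$ has a primitive Hodge class $\gamma\in H_6(Y,\Z)$ with $\gamma^2=-14$, such that the form
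\begin{equation}\label{cat}
(A,A')\mapsto\int_\gamma\Res\frac{AA'\,\Omega}{\Phi^4}
\end{equation}
is nondegenerate on the $28$-dimensional piece $R_2(\Phi)$ of the Jacobian ring.
\end{proposition}
\begin{proof}
We use Pham's description of the primitive homology $L$ \cite[Cor.~2.2]{Lo}. Let $G=\mu_3^8/\mu_3$, with generators $u_i$. Then $L$ is generated over $\Z[G]$ by a cycle $\mathbf e$ which is alternating under permutations of seven of the coordinates, and
$$\phi \mathbf e\cdot\psi \mathbf e=-3^{-7}\sum_{\chi}\chi(\phi)\overline{\chi(\psi)}\prod_i(1-\chi(u_i)).$$
Let $\zeta=e^{2\pi i/3}$. The characters of type $(3,3)$ are the $\chi_E$, indexed by sets $E$ of four coordinates, with $\chi_E(u_i)=\zeta^2$ for $i\in E$ and $\chi_E(u_i)=\zeta$ otherwise. For these the product above equals $81$.

Index the coordinates by $\mathbb F_7\cup\{\infty\}$. Let $\omega$ be the cubic character of $\mathbb F_7^*$ with $\omega(2)=\zeta$. For $m\in\mathbb F_7$ and $k\in\{1,2,4\}$, put
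$$\lambda(\{\infty,m,m\pm k\})=\omega(k),\qquad\lambda(\{m\pm2k,m\pm3k\})=\overline{\omega(k)}.$$
These are $21$ pairs of complementary sets. Put $\lambda(E)=0$ for all other $E$. Define $\gamma=\phi\mathbf e\in L\otimes\mathbb R$ by $\chi_E(\phi)=3\lambda(E)$, and $\chi(\phi)=0$ for the remaining characters. Then $\gamma$ has type $(3,3)$ and $\gamma^2=-9\cdot42/27=-14$.

\emph{Integrality.} Let $\Psi(y)=\sum_E\lambda(E)\prod_{i\in E}y_i$. For $g\in\mu_3^8$, the real number $9\,\gamma\cdot g\mathbf e$ is $\Psi(\bar g)$ times a unit of $\Z[\zeta]$, so it is an integer. At $(1,\dots,1)$, the polynomial $\Psi$ and its first derivatives vanish, since $\sum_k\omega(k)=0$. Every pair of indices lies in nine of the $42$ sets, so the second derivatives there are divisible by $1-\zeta$. Since $\Psi$ is affine in each variable, Taylor's formula shows that $(1-\zeta)^3$ divides $\Psi(\bar g)$. An integer divisible by $(1-\zeta)^3$ is divisible by $9$, so $\gamma\in L^*$. The nonzero classes of $L^*/L\cong\Z/3$ have nonintegral square, so $\gamma\in L$.

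\emph{Nondegeneracy.} The period of $\prod_{i\in E}y_i\,\Omega/\Phi^4$ over $\mathbf e$ is nonzero, and depends only on whether $E$ contains the distinguished coordinate of $\mathbf e$. Take the basis $y_iy_j$, $i\neq j$, of $R_2(\Phi)$. Up to rescaling this basis and complex conjugation, the entry of \eqref{cat} at two pairs is $\lambda$ of their union, and is $0$ if they meet.

Reduce this matrix modulo a prime of $\Z[\zeta]$ over $7$. Its kernel is stable under the translation group $\Z/7$, so if it is nonzero it contains an invariant vector. There are four orbits of pairs: those containing $\infty$, and those with difference $\pm k$ for $k=1,2,4$. Listing the three splittings of each set above into two pairs, we find that the matrix on invariant vectors is symmetric with entries
$$n_{\infty\infty}=0,\quad n_{\infty k}=2\omega(k)+\omega(k/2),\quad n_{kk}=2\bar\omega(k)+2\bar\omega(k/2),\quad n_{k,4k}=\bar\omega(k).$$
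After multiplying row and column $k$ by $\bar\omega(k)$, these become $0$, $2+\zeta^2$, $-2\zeta^2$ and $\zeta$. The determinant is then $-3(2+\zeta^2)^2(2\zeta^2+\zeta)^2$. It has absolute value $27$, so it is prime to $7$.
\end{proof}

\subsection{The Normal Function}
Let $Y\subseteq\BP^7$ be a smooth cubic with equation
$$\Phi=F+tG_2+t^2G_1+t^3G_0,\qquad G_i\in S_i,$$
and suppose $X=Y\cap\{t=0\}$ is smooth. A primitive class $\gamma\in H_6(Y,\Z)$ lifts to $H_6(Y\setminus X,\Z)$, uniquely up to tubes over $H_5(X,\Z)$. Let $\int$ denote $(2\pi i)^{-2}$ times the integral over the tube in $\BP^7$ around a lift. For a quadric $A$ and a cubic $B$ in $(x,t)$, put
$$\nu(A)=\int\frac{A\,\Omega}{t\,\Phi^3},\qquad\mu(B)=\int\frac{B\,\Omega}{t^2\Phi^3}.$$
The class $\gamma$ is Hodge exactly when $\nu$ kills the eight-dimensional space of multiples of $t$. In that case $\nu|_{S_2}\in T_F$ represents the Abel--Jacobi invariant of $\gamma$ in $JX$. As the hyperplane varies, it is the normal function of $\gamma$.

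\begin{lemma}\label{intheta}
If $\gamma$ is a primitive Hodge class with $\gamma^2=-14$, then $\nu\in\Theta$.
\end{lemma}
\begin{proof}
It suffices to treat a Lefschetz pencil of hyperplane sections of $Y$. It has $3\cdot2^6=192$ nodal fibers. Let $\mathcal V$ be the bundle of hyperplanes over the pencil, of rank $7$ and degree $-1$. By Section \ref{nodal}, the extended Hodge bundle is $(\Sym^2\mathcal V^*/\mathcal V)\otimes\det\mathcal V^*$, of degree $9+21=30$. For a nodal fiber $X_0$ we have $H^6(X_0,\Z)=\Z$, so $\gamma$ lifts to $Y\setminus X_0$. Hence the coordinates $z(\nu)$ are holomorphic there.

Let $\varpi$ be the flat $2$-form on the family of tori which represents the polarization. In flat real coordinates $\nu^*\varpi=\frac12\langle d\nu\wedge d\nu\rangle$. The class of $d\nu$ in $H^1(\BP^1,j_*R^5)$ is the image of $\gamma$ in the Leray spectral sequence \cite{Zu}. Its square is $\pm\gamma^2$, because $\gamma$ is primitive. There are no boundary terms, as $z(\nu)$ is holomorphic at the punctures. So $\int_{\BP^1}\nu^*\varpi=7$.

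Suppose $\theta(\nu)\not\equiv0$. Consider the invariant norm
$$\|\theta\|=(\det\im\tau)^{1/4}\,e^{-\pi\im z^t(\im\tau)^{-1}\im z}\,|\theta|$$
along $\nu$. Up to logarithmic factors it vanishes to order at least $\frac18$ at each puncture. The Poincar\'e--Lelong formula gives
$$24=\frac{192}8\le\frac{30}2+7=22,$$
which is absurd.
\end{proof}

\begin{theorem}\label{param}
Let $t$ be a general linear form, and let $\mathcal N$ be the germ at the Fermat cubic of the locus of $\Phi$ on which the class of Proposition \ref{fermat} remains Hodge. Then $\mathcal N$ is smooth and $\Phi\mapsto F$ is a submersion on it. On each fiber, $\nu$ is a map of rank $20$ into $\Theta\subseteq JX$, and the image of its differential is the hyperplane $G_2^\perp\subseteq T_F$.
\end{theorem}
\begin{proof}
A variation fixing $F$ has the form $\dot\Phi=tA$, and then $\dot\nu(A')$ is a nonzero constant times \eqref{cat}. So $\dot\nu$ runs through all of $R_2(\Phi)^*$. Multiplication by $t$ is injective on $R_1(\Phi)$ at the Fermat cubic, hence nearby. Thus the eight equations of $\mathcal N$ are independent in these directions, which gives the first assertion. Along a fiber, $\dot\nu$ runs through the dual of $R_2(\Phi)/tR_1(\Phi)=H_F/\C G_2$, which has dimension $20$. Lemma \ref{intheta} completes the proof.
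\end{proof}

\subsection{Differential Equations}
\begin{theorem}\label{eqX}
Let $X$ be a smooth cubic fivefold with $JX$ indecomposable. For every $f\in\cG(JX)$ there is $g\in S_1$ such that
$$P_\ell(\partial)f=\ell g\quad\text{in }H_F,\qquad\text{for all }\ell\in S_1.$$
\end{theorem}
\begin{proof}
The condition is closed and analytic on the connected set of such $F$, and this set is dense because the monodromy is Zariski dense. So we may assume that $F$ lies in the image of $\mathcal N$. Represent $z_j$ by quadrics $A_j$ depending holomorphically on $F$. Fix $\ell$, and let $\partial^i$ be the derivative with respect to $F$ in the direction $\ell A_i$. With subscripts on $\theta$ denoting derivatives in $z$, the heat equation reads
$$\partial^i\theta=\sum_{j,k} P_{ijk}\theta_{jk},\qquad P_{ijk}=P_\ell(A_i,A_j,A_k).$$
The form $(\partial^iA_j/F^3-3\ell A_iA_j/F^4)\Omega$ has zero $a$-periods. Antisymmetrizing gives
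\begin{equation}\label{sym}
\partial^iA_j=\partial^jA_i\quad\text{in }H_F.
\end{equation}

Take $\Phi\in\mathcal N$ over $F$ such that $\nu$ is a smooth point of $\Theta$. A substitution $x\mapsto x+tv$ preserves $F$ and $\nu$, and adds $\partial_vF$ to $G_2$. So we may assume $G_2=\sum\xi_jA_j$ in $S_2$. By Theorem \ref{param}, $\theta_j(\nu)=c\,\xi_j$ with $c\ne0$.

For a cubic $B$, the form $\partial_t(B/t\Phi^3)\,\Omega$ is exact. Since $\nu$ kills multiples of $t$, this gives
\begin{equation}\label{parts}
-3\int\frac{B\,\partial_t\Phi\,\Omega}{t\,\Phi^4}=\mu(B)-\nu(\partial_tB)=\mu(B|_{t=0}).
\end{equation}
Taking $B=\dot\Phi$ tangent to $\mathcal N$, we get $\dot\nu(G_2)=\mu(\dot F)$. Here $\dot F$ is arbitrary. Differentiating $\theta(\nu)=0$ with $\dot F=\ell A_j$ therefore yields
\begin{equation}\label{dtheta}
\partial^j\theta=-c\Big(\mu(\ell A_j)+\sum_i\xi_i\,\nu(\partial^jA_i)\Big).
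\end{equation}

Now move along the curve $\Phi(x,t+s\ell)$ in the Hodge locus. At $s=0$ we have $\dot\Phi=\ell\,\partial_t\Phi$, so $\dot F=\sum\xi_i\ell A_i$ and $\dot G_2=2\ell G_1$. By \eqref{parts} with $B=\ell A_j$, and then by \eqref{sym} and \eqref{dtheta}, the coordinates $z_j=\nu(A_j)$ satisfy
$$\dot z_j=\mu(\ell A_j)+\sum_i\xi_i\,\nu(\partial^iA_j)=-c^{-1}\partial^j\theta.$$
Hence $c\,\frac{d}{ds}\theta_m=\sum P_{ijk}(\theta_i\theta_{jkm}-\theta_{im}\theta_{jk})$. Along the curve we have $\sum\theta_mA_m=c(s)G_2$ in $H_F$. Differentiating this and writing $d\theta=\sum\theta_mA_m$, we obtain
\begin{equation}\label{flow}
\sum P_{ijk}(\theta_i\theta_{jkm}-\theta_{im}\theta_{jk})A_m=\dot c\,d\theta+2c^2\ell G_1-\sum\theta_i\theta_j\,\partial^iA_j.
\end{equation}

Let $\theta^{(k)}$ be the term of degree $k$ of $\theta$ at $\nu$. The section $K_\nu$ has quadratic term $-(d\theta)^2$ and quartic term $f=(\theta^{(2)})^2-2\theta^{(1)}\theta^{(3)}$. By the Leibniz rule, $P_\ell(\partial)f$ is $-6$ times the left side of \eqref{flow}, plus a multiple of $d\theta$. Define $\Xi_\ell:\Sym^2H_F\to H_F$ by $z_iz_j\mapsto\partial^iA_j$, and define a linear map
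$$\mathcal E:\Gamma_0\to\Hom(S_1,H_F)/S_1,\qquad f_2+f_4+\cdots\ \mapsto\ \big(\ell\mapsto P_\ell(\partial)f_4+6\,\Xi_\ell(f_2)\big).$$
Here $S_1$ is embedded by multiplication. We have shown that
$$\mathcal E(K_\nu)=h(\nu)\otimes d\theta(\nu)\quad\text{for some }h(\nu)\in S_1^*,$$
for $\nu$ in an open subset of $\Theta$. By Lemma \ref{polar}(1), no multiplication map has rank one. So $h\mapsto h\otimes d\theta$ is injective modulo $S_1$ at every smooth point of $\Theta$. By (T2), $h$ extends to a section of $S_1^*\otimes\mathcal O_\Theta(\Theta)$, first over the smooth locus and then over $\Theta$, and so it is linear in $d\theta$. Thus $\mathcal E(K_\nu)$ is a fixed linear function of the quadratic term of $K_\nu$. By (T1), $\mathcal E$ vanishes on $\Gamma_{00}$.
\end{proof}

\section{Torelli Theorem for Fano Threefolds of Genus Four}\label{s5}

\subsection{Main Theorem}
\begin{theorem}\label{main}
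Let $Z,Z'\subseteq\BP^5$ be smooth intersections of a quadric and a cubic. If $JZ\cong JZ'$ as principally polarized abelian varieties, then $Z$ and $Z'$ are projectively equivalent.
\end{theorem}

\subsection{Strategy of the Proof}
We mark the objects attached to $Z'$ by a prime. The isomorphism identifies $H_Z$ with $H_{Z'}$, and $\cG(JZ)$ with $\cG(JZ')$. Let $\cK$ be the kernel of $\Sym^3\Hh\to S_6$.\\
\textbf{Step 1.} Show that the cubic forms $P'_{\ell'}$ of $Z'$ vanish on $\cK$.\\
\textbf{Step 2.} Deduce that $Z$ and $Z'$ share a four-dimensional space of cubic forms, and recover the Jacobian ideal from it.

We first make some elements of $\cA$ explicit, and transfer Theorem \ref{eqX} to $Z$.

\subsection{Matrices of Corank Three}
For a space $K$ of linear forms with basis $k_i$, let $\det_K$ be the determinant of the matrix $(k_ik_j)$, computed in the symmetric algebra of $\Sym^2K$.

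\begin{lemma}\label{local}
Let $K\subseteq W$ be general of dimension three, and let $\mu\in K^*$ be general. There is a linear map $K\to S_1\otimes\D$, $k\mapsto\tilde k$, with $\tilde k\equiv k+\eta\mu(k)x_0 \pmod{\eta W}$, such that $\cA\otimes\D$ contains
$$(\det\nolimits_{\tilde K_2})^2\quad\text{and}\quad(\tilde k^2)\cdot\det\nolimits_{\tilde K}$$
for all planes $K_2\subseteq K$ and all $k\in K$.
\end{lemma}
\begin{proof}
By Lemma \ref{polar}(2), there is $(M,w)\in T_Z$ with $\ker M=K$ and $w|_K=-\mu$. Moreover $T_Z$ surjects onto the symmetric forms on $K$. So we can lift this point to $v_0\in T_Z\otimes\D$ at which $M-\eta ww^t$ has a free kernel of rank three. Lift $k\in K$ linearly to $k_\eta$ in this kernel, and put $\tilde k=k_\eta-\eta w(k)x_0$. Taking the Schur complement shows that the expansion of $D$ at $v_0$ begins with a unit times $\det_{\tilde K}$. The coefficient of $s^2$ in $f_{v_0+sv}$ then shows that $\cA\otimes\D$ contains the quartic part of $\det(V+U)\det(V-U)$. Here $U=(\tilde k_i\tilde k_j)$, and $V$ is any constant symmetric $3\times3$ matrix.

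For $V$ of rank one this gives $(\det_{\tilde K_2})^2$. For $V=\operatorname{diag}(0,1,1)$ it gives $(\tr m)^2-2U_{11}\det U$, where $m=(U_{11}U_{ij}-U_{1i}U_{1j})_{i,j\ge2}$. Note that $\det m=U_{11}\det U$. The quartics $m(n,n)^2$ are of the first kind, and their average over real unit vectors $n$ is $\frac18(3(\tr m)^2-4\det m)$. So $U_{11}\det U\in\cA\otimes\D$.
\end{proof}

\begin{corollary}\label{indec}
$JZ$ is indecomposable for every smooth $Z$.
\end{corollary}
\begin{proof}
Let $JZ=A_1\times A_2$ be a polarized decomposition. The involution $\iota=(1,-1)$ fixes every section of $\mathcal O(2\Theta)$. By Proposition \ref{lower} it fixes $(\det_{\tilde K_2})^2$, so it preserves the module $\Sym^2\tilde K_2\subseteq H_Z\otimes\D$ spanned by the third derivatives. Intersecting two such modules, we see that $\tilde k^2$ is an eigenvector. The eigenvalue is the same for all general $k\in W$. So $\Sym^2W$ lies in one eigenspace, and the coefficient of $\eta$ shows that $x_0W$ lies there too. Thus $\iota=\pm1$.
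\end{proof}

\begin{proposition}\label{upper}
Let $Z$ be smooth and $f\in\cG(JZ)$. There is $g\in S_1$ with $P_\ell(\partial)f=\ell g$ in $H_Z$ for all $\ell\in W$. In particular, the map $\ell\mapsto P_\ell(\partial)f$ is zero or has rank at least four.
\end{proposition}
\begin{proof}
By Corollary \ref{indec} and (T2) the condition is closed, so we may assume $e=1$. Consider the standard basis of theta functions of second order along $F_s=F+sx_0^3$, and divide by $q^{1/4}$ those whose first index is half-integral. The limits span the functions
$$\psi(z')\quad\text{and}\quad e^{2\pi iz_1}\psi(z'+b)+e^{-2\pi iz_1}\psi(z'-b),\qquad\psi\in H^0(JZ,\mathcal O(2\Theta)).$$
By (T2), the $2$-jets of the first kind fill $\C\oplus\Sym^2H_Z$. Since $2b\ne0$, those of the second kind supply $z_1^2$ and $z_1H_Z$. So the $2$-jet map is onto at $s=0$, and its kernels form a vector bundle near $s=0$. In particular the nearby $JX_s$ are indecomposable, and $f$ is a limit of elements of $\cG(JX_s)$. Now apply Theorem \ref{eqX} and Lemma \ref{ivhs}(2). By Lemma \ref{polar}(1), multiplication by a nonzero $g$ has rank at least four on $W$. This gives the convergence of $g$ and the last assertion.
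\end{proof}

\subsection{Proof for Step 1}
\begin{proposition}\label{step1}
For every $\ell'\in W'$, the pullback of $P'_{\ell'}$ to $\Sym^3\Hh$ vanishes on $\cK$.
\end{proposition}
\begin{proof}
Write $P$ for a variable member of the family $P'_{\ell'}$. Combining Proposition \ref{lower} for $Z$ with Proposition \ref{upper} for $Z'$, we get the following rule.
\begin{itemize}
\item[$(*)$] If $f\in\cA\otimes\D$ and all $P(\partial)f$ lie in one free direct summand of $H_Z\otimes\D$ of rank at most three, then all $P(\partial)f$ are zero.
\end{itemize}
Indeed, apply the rank bound first modulo $\eta$, and then to the coefficient of $\eta$.

Grade $\cK=\cK_0\oplus\cK_1\oplus\cK_2$ by the degree in $x_0$. We use the decomposition $\Sym^3\Sym^2=\Sch_6\oplus\Sch_{42}\oplus\Sch_{222}$ into Schur functors.

\emph{Degrees zero and one.} Take $K$ and $\mu$ as in Lemma \ref{local}. By $(*)$, $P(\partial)$ kills $(\det_{\tilde K_2})^2$. Since $\det_{\tilde K_2}$ is a nondegenerate quadratic form in three variables, $P$ vanishes on $\det_{\tilde K_2}\cdot\Sym^2\tilde K_2$. These spaces span $\Sch_{42}\tilde K$.

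Next let $f=(\tilde k^2)\cdot\det_{\tilde K}$. Its partial derivatives vanish on matrices of rank one, so they lie in $\Sch_{42}\tilde K\oplus\D\det_{\tilde K}$. On this module $P$ agrees with $\alpha\det(\partial)$ for some $\alpha\in\D$. So $P(\partial)f=\alpha\det(\partial)f$. Now $\det(\partial)f$ is a nonzero multiple of $\tilde k^2$, by Schur's lemma and because $\det(\partial)$ is adjoint to multiplication by $\det$. By $(*)$, $\alpha=0$.

Thus $P$ vanishes on $\Sch_{42}\tilde K\oplus\Sch_{222}\tilde K$. Modulo $\eta$, these spaces span $\cK_0$ as $K$ varies. Modulo $\cK_0$, the coefficients of $\eta$ are their images under the derivation $k\mapsto\mu(k)x_0$. These images span $\cK_1$, because the irreducible representations $\Sch_{42}S_1$ and $\Sch_{222}S_1$ are generated from their parts of degree zero by such derivations.

\emph{Degree two.} First note that all partial derivatives of elements of $\cA$ lie in $\cK$. Indeed, by \eqref{dphi} the generators of $\cA$ are the coefficients of $N_{00}^2$ and $N_{00}$ in the part of $\det(N+N')\det(N-N')$ that is quartic in $N'$. This quartic is singular along the matrices of rank one, because a determinant is affine in such a direction.

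Write $y=(U,u)$ and $v=(M,w)$. The coefficient of $\eta$ in $f_v$ has degree at most two in $u$. Its part of degree two in $u$ is the $U$-quadratic part of $-2\det(M-U)\,u^t\adj(M+U)\,u$. By Lemma \ref{polar}(2), we may put $v=v_0+sv_1$, where the matrix of $v_0$ has a general plane $K_2$ as kernel, and that of $v_1$ restricts to any given form $V$ on $K_2$. The coefficient of $s$ is, after scaling, an element $f\in\cA$ whose part of degree two in $u$ is
$$f_V=\det U\cdot u^t\adj(V)\,u-\langle V,U\rangle\cdot u^t\adj(U)\,u.$$
Here $U$ and $u$ are restricted to $K_2$, and $\langle V,U\rangle=\tr(\adj(V)U)$.

The partial derivatives of $f-f_V$, and the $u$-derivatives of $f_V$, lie in $\cK_0\oplus\cK_1$. So $P(\partial)f\in\Sym^2K_2$, and it is zero by $(*)$. Hence $P$ kills
$$\partial_{V'}f_V=\langle V',U\rangle\,u^t\adj(V)u-\langle V,U\rangle\,u^t\adj(V')u-\langle V,V'\rangle\,u^t\adj(U)u$$
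for all $V,V'$. The skew and symmetric parts in $(V,V')$ span $\Sch_{31}K_2$ and $\Sch_{22}K_2$. As $K_2$ varies, they span
$$\cK_2=\ker\big(\Sym^2W\otimes\Sym^2(x_0W)\to x_0^2\Sym^4W\big)=\Sch_{31}W\oplus\Sch_{22}W.\qedhere$$
\end{proof}

\subsection{Proof for Step 2}
\begin{lemma}\label{eight}
$\dim\Hh^3/I_2\Hh^2\le8$.
\end{lemma}
\begin{proof}
The image of this space in $R_6$ vanishes on the Jacobian scheme $\Sigma$, so it has dimension at most $7-e$. An element of the kernel has the form $\sum_{i=0}^6(\alpha_ix_0^4+\lambda_ix_0^3)\,\partial_iF$, with $\alpha_i\in\C$ and $\lambda_i\in W$. Its coefficients of $x_0^5$ and $x_0^4$ vanish. With $\alpha=(\alpha_1,\dots,\alpha_6)$, this says
$$\partial_\alpha Q=0,\qquad\partial_\alpha C+\sum_{i\ge1}\lambda_i\partial_iQ+\alpha_0Q=0.$$
Evaluating at $\alpha$ gives $C(\alpha)=0$, so $\alpha=0$ because $Z$ is smooth. Modulo $x_0^2$ times the Koszul relations, three parameters remain: $\alpha_0$, the class of $\lambda_0$ modulo the $\partial_iQ$, and a linear syzygy of the $\partial_iQ$ modulo the Koszul ones. So the kernel has dimension at most $1+2(e-1)$. The total is at most $6+e$.
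\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{ivhs}(1) and \ref{koszul}(2), the map $\ell\mapsto P_\ell$ is injective, and so is $\ell'\mapsto P'_{\ell'}$. Apply Proposition \ref{step1} to the pairs $(Z,Z)$ and $(Z,Z')$. Both six-dimensional families then lie in the dual of $\Hh^3/I_2\Hh^2$. By Lemma \ref{eight}, there are four-dimensional subspaces $U\subseteq W$ and $U'\subseteq W'$, and an isomorphism $\ell\mapsto\ell'$ between them, with $P_\ell=P'_{\ell'}$.

Let $\pi:\Hh'\to H_{Z'}=H_Z\subseteq R_2$ be the quotient map. For $g\in S_1'$ and $\ell_1,\ell_2\in U$, we have
$$\kappa_Z\big(\ell_1\pi(\ell_2'g)\big)=\kappa_{Z'}(\ell_1'\ell_2'g).$$
The right side is symmetric in $\ell_1,\ell_2$. By Lemma \ref{ivhs}(1), $\ell_1\pi(\ell_2'g)=\ell_2\pi(\ell_1'g)$ in $R_3$. By Lemma \ref{koszul}(2), there is a unique $j(g)\in S_1$ with $\pi(\ell'g)=\ell\,j(g)$ for all $\ell\in U$. The same lemma for $Z'$ shows that $j$ is injective, hence an isomorphism. Applying Lemma \ref{koszul}(2) to $\ell\mapsto j(\ell')$, we get $j(\ell')=c\ell$ with $c\ne0$. Identify $S_1'$ with $S_1$ by $j$, and rescale $\pi$. Then $U'=U$, and
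$$\pi(\ell g)=\ell g\ \text{ in }R_2\qquad\text{for all }\ell\in U,\ g\in S_1.$$

Let $k\in W'$, $g\in S_1$ and $\ell_1,\ell_2\in U$. Consider
$$r=\pi(kg)\cdot\pi(\ell_1\ell_2)-\pi(k\ell_1)\cdot\pi(g\ell_2)\in\Sym^2H_Z.$$
Then $r\cdot H_Z$ lies in the image of $\cK'$. By Proposition \ref{step1} with $Z$ and $Z'$ exchanged, all $P_\ell$ vanish on it. By Lemma \ref{ivhs}(3), $r$ is zero in $R_4$, that is,
$$(\pi(kg)-kg)\,\ell_1\ell_2=0\quad\text{in }R_4.$$
Using Lemma \ref{koszul}(2) twice, we get $\pi(kg)=kg$. So $\pi$ is the restriction of the quotient map $S_2\to R_2$. Its kernel $I_2(F')$ therefore lies in $I_2(F)$, and both have dimension seven.

Two forms of the same degree with the same Jacobian ideal are projectively equivalent \cite[Prop.~1.1]{Do}. So $\{F=0\}$ and $\{F'=0\}$ are projectively equivalent. Finally, $Z$ is the scheme of lines on $\{F=0\}$ through its only singular point, and likewise for $Z'$.
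\end{proof}

\section{Relations to Other Work}\label{s6}

\subsection{Birational Geometry}
Iskovskikh and Pukhlikov \cite{IP} proved that a general $Z$ is birationally rigid. The irrationality of every smooth $Z$ was recently obtained in \cite{BGKM} with the theory of atoms. Our results give the following statement for all smooth members of the family.

\begin{corollary}
$JZ$ is never the Jacobian of a curve. Two smooth intersections of a quadric and a cubic in $\BP^5$ are birational only if they are isomorphic.
\end{corollary}
\begin{proof}
On a Jacobian, the quartics in $\cG$ vanish along the canonical curve \cite{GG}. We show that $\cA$ has at most one common zero $y=(U,u)$ in $\BP T_Z$. By Lemma \ref{local}, $U$ has rank at most one. Suppose $U=xx^t\ne0$. Then the coefficient of $\eta$ in $f_v(y)$ is a nonzero constant times the product of $x^t\adj(M)x$ and the determinant of $M$ bordered by $x$ and $u$. By Lemma \ref{polar}(2), it vanishes for all $v$ only if $u=tx$ for some $t$. But then $y\in T_Z$ says that $Q(x)=0$ and $t\,dQ+dC=0$ at $x$, so $Z$ is singular. Hence $U=0$, and $u$ lies in the kernel of $Q$.

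By \cite{CG}, the indecomposable factors of the intermediate Jacobian that are not Jacobians are birational invariants. Now apply Corollary \ref{indec} and Theorem \ref{main}.
\end{proof}

\subsection{A Question on Singular Points}
Kempf and Schreyer \cite{KS} recovered curves from the first two terms of the theta function at a singular point. When $Q$ is smooth, the terms $d$ and $\varphi$ in Proposition \ref{lower} are an analogue of this, with the points $\pm b$ in place of the two trigonal pencils on a curve of genus four. Proposition \ref{upper} allowed us to use these points without characterizing them, and we do not know the answer to the following.

\begin{question}
For $Z$ on a smooth quadric, are $\pm b$ the only points of multiplicity six on $\{\theta_Z=0\}\subseteq JZ$?
\end{question}

\end{document}
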